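\documentclass{amsart}
\usepackage{amssymb}

\title{A Weyl law for extremal eigenvalues on tori and Klein bottles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\begin{abstract}
A harmonic map from a surface to a sphere, and in particular a minimal immersion, defines a metric
which is extremal for an eigenvalue of some rank $N$. On tori and Klein bottles this rank has been
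computed for several families with a continuous symmetry. We estimate it for all harmonic maps, with no
symmetry assumption and uniformly in the dimension of the sphere. In each conformal class on a torus or
a Klein bottle it is shown that:
\begin{enumerate}
\item Every extremal value of $\lambda_N\Area$ equals $4\pi N+O(\sqrt N)$.
\item The multiplicity of the extremal eigenvalue is $O(\sqrt N)$.
\item Maximal metrics exist for only finitely many eigenvalues.
\end{enumerate}
The dependence on the conformal class is explicit. We also obtain the asymptotics of the Morse index
of minimal tori in $\mathbb S^3$. The proofs rest on an exact identity: on a torus, the mean of the
rank over all flat line bundles is the Dirichlet integral of the map divided by $4\pi$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Extremal metrics and their ranks}

Let $(M,g)$ be a closed surface with nonnegative Laplacian $\Delta$ and eigenvalues
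\[
0=\lambda_0(M,g)<\lambda_1(M,g)\leq\lambda_2(M,g)\leq\dots
\]
Put $\Lambda_i(M,g)=\lambda_i(M,g)\Area(M,g)$. By results of Nadirashvili and of El Soufi and Ilias
(\cite{N96}, \cite{EI}), extremal metrics of $\Lambda_i$ in a conformal class come from harmonic maps to
spheres, and extremal metrics among all metrics come from minimal immersions.

Let $u:M\to\mathbb S^n$ be a nonconstant harmonic map, so that $\Delta u=|du|^2u$. The components of $u$
are eigenfunctions with eigenvalue $2$ of the metric $g_u=\frac12|du|^2g$, which may have conical points.
If $u$ is a minimal immersion, then $g_u$ is the induced metric.

\begin{definition}
The \emph{rank} $N(u)$ is the number of negative eigenvalues of $\Delta-|du|^2$, and the
\emph{multiplicity} $\nu(u)$ is the dimension of its kernel. We also set
\[
e(u)=\frac1{4\pi}\int_M|du|^2=\frac{\Area(M,g_u)}{2\pi}.
\]
\end{definition}

The rank is also called the spectral index. It is the least $i$ with $\lambda_i(M,g_u)=2$. The metric
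$g_u$ is extremal for $\Lambda_{N(u)}$ in its conformal class, and the extremal value is $4\pi e(u)$.
The equation for $u$ does not tell us what $N(u)$ is. Here is what is known.
\begin{enumerate}
\item On tori and Klein bottles the rank was found by separation of variables for Lawson's bipolar
surfaces (Lapointe \cite{Lap}), for Lawson's surfaces and Otsuki tori (Penskoi \cite{P12}, \cite{P13}),
for bipolar Otsuki tori (Karpukhin \cite{K14}), and for other equivariant families (see \cite{Mor}).
\item On $\mathbb S^2$ and $\mathbb RP^2$ harmonic maps are algebraic, and their ranks are studied by
twistor methods (\cite{Ej}, \cite{K21}).
\item Korevaar's inequality \cite{Kor} gives $e(u)\leq C\,N(u)$ on any fixed surface. Linear upper
bounds for the index of a minimal surface are found in \cite{EM}. These results do not identify a
leading term.
\item On a torus or a Klein bottle, $\nu(u)\leq 2N(u)+4$ by the nodal bounds of Nadirashvili
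(\cite{N88}, see also \cite{BH}).
\end{enumerate}
Weyl's law suggests that $N(u)$ is close to $e(u)$. It cannot be applied here, because we look at a
single eigenvalue of each metric $g_u$, and these metrics may concentrate at arbitrarily small scales.
Indeed, every conformal class contains metrics with $\Lambda_i$ close to $8\pi i$, which is twice the
Weyl value (\cite{CE}). We show that extremal metrics obey Weyl's law nevertheless.

\subsection{Spectral properties of harmonic tori and Klein bottles}

If $M$ is a torus conformal to $\C/(\Z+\tau\Z)$, with $|\tau|\geq1$, $|\operatorname{Re}\tau|\leq\frac12$
and $\operatorname{Im}\tau>0$, put $\varkappa=\operatorname{Im}\tau$. If $M$ is a Klein bottle, let
$\varkappa$ be this number for the orientable double cover.

\begin{theorem}\label{thm1}
There is an absolute constant $C$ such that every nonconstant harmonic map $u$ from a torus or a Klein
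bottle to a round sphere of any dimension satisfies
\[
|N(u)-e(u)|+\nu(u)\leq C\left(\sqrt{\varkappa\,e(u)}+\varkappa\right).
\]
\end{theorem}

The theorem implies $e(u)\leq 2N(u)+C'\varkappa$. Hence the extremal values in a fixed conformal class
satisfy
\[
\Lambda_N(M,g_u)=4\pi N+O(\sqrt N),\qquad \nu(u)=O(\sqrt N).
\]
For minimal tori and Klein bottles the rank is asymptotic to $\Area/2\pi$ whenever
$\Area/\varkappa\to\infty$.

\smallskip
\noindent{\bf Remark.} The exponent $\frac12$ in Theorem \ref{thm1} is optimal on every torus. The
condition $\Area/\varkappa\to\infty$ cannot be replaced by $\Area\to\infty$, as Lawson's bipolar
surfaces show. Both facts are checked in section \ref{sharp}.

\smallskip
The leading term comes from an identity with no error. Let $M=\C/\Gamma$ be a flat torus and let
$\Gamma^*=\{\xi\in\R^2:\xi\cdot\Gamma\subset2\pi\Z\}$. For $\theta\in\R^2$, let $n(\theta)$ be the number
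of negative eigenvalues of
\begin{equation}\label{H}
H(\theta)=(-i\partial_x+\theta_1)^2+(-i\partial_y+\theta_2)^2-|du|^2 .
\end{equation}
The function $n$ is $\Gamma^*$-periodic, and $n(0)=N(u)$.

\begin{theorem}\label{thm2}
For every nonconstant harmonic map $u$ from a torus to a round sphere, the mean value of $n(\theta)$ over
$\R^2/\Gamma^*$ is equal to $e(u)$.
\end{theorem}

\subsection{Maximal metrics and the Morse index}

Let $\Lambda_i(M,[g])$ be the supremum of $\Lambda_i$ over the conformal class of $g$. Attaching a round
sphere gives (\cite{CE})
\begin{equation}\label{bubble}
\Lambda_i(M,[g])\geq\Lambda_{i-1}(M,[g])+8\pi .
\end{equation}
On the sphere and the projective plane, equality holds for all $i\geq2$ (\cite{KNPP}, \cite{K21}). On
tori and Klein bottles it holds from some index on.

\begin{theorem}\label{thm3}
There is an absolute constant $C$ with the following property. If $(M,g)$ is a torus or a Klein bottle
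and $i\geq C\varkappa$, then \eqref{bubble} is an equality and no smooth metric attains
$\Lambda_i(M,[g])$.
\end{theorem}

Thus finitely many terms determine the whole conformal spectrum. Lawson's bipolar construction turns
Theorem \ref{thm1} into a statement about the second variation of area.

\begin{corollary}\label{morse}
The Morse index and the nullity of an immersed minimal torus of area $a$ in $\mathbb S^3$ satisfy
\[
\left|\operatorname{index}-\frac a\pi\right|+\operatorname{nullity}\leq C\left(\sqrt{\varkappa a}+\varkappa\right),
\]
where $C$ is an absolute constant.
\end{corollary}

\noindent{\bf Remark.} Kao, Lai and Osting \cite{KLO} conjectured that the supremum of $\Lambda_i$ over
all metrics on the torus is $8\pi^2/\sqrt3+8\pi(i-1)$. This is known for $i=1$ (\cite{N96}) and was
recently obtained for $i=2$ (\cite{Pig}). We do not settle the conjecture, since Theorem \ref{thm3} says
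nothing about indices below $C\varkappa$.

\subsection{Plan of the paper}
In section 2 we identify $n(\theta)$ with the dimension of the kernel of a first order operator built from
$u$. In section 3 we use these kernels to cut the Fermi curve of $H$ into two halves, prove Theorem
\ref{thm2}, and bound the area of the curve near its real points. Section 4 deduces Theorem \ref{thm1} and
its consequences. The last section discusses examples and relates the method to earlier work on spectral
curves.

\section{Twisted Laplacians on a harmonic torus}

\subsection{Basic facts}\label{basic}

Until section \ref{klein}, $M=\C/\Gamma$ is a flat torus of area $1$, with coordinate $z=x+iy$. We write
$e=e(u)$ and
\[
U=\tfrac14|du|^2=\partial u\cdot\db u,\qquad\text{so that}\qquad\int_MU=\pi e.
\]
The dot denotes the complex bilinear product. We allow $\theta\in\C^2$ in \eqref{H} and introduce
\[
\alpha=\tfrac12(i\theta_1+\theta_2),\qquad\beta=\tfrac12(i\theta_1-\theta_2),\qquad w=\alpha+\bar\beta .
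\]
Then
\[
-\tfrac14H(\theta)=(\partial+\alpha)(\db+\beta)+U,\qquad|w|=|\operatorname{Im}\theta|.
\]
The real plane $\R^2=\{w=0\}$ is identified with $\C$ through $\beta$, and we write $n(\beta)$ accordingly.
The lattice $\Gamma^*$ becomes a lattice $L\subset\C$ of covolume $\pi^2$. On the Fourier mode indexed by
$\mu\in L$, the operators $\db$ and $\partial$ act as $\mu$ and $-\bar\mu$. The number $n(\beta)$ is the
index of the form
\[
Q_\beta(f)=\|(\db+\beta)f\|^2-\int_MU|f|^2 .
\]

Let $\theta$ range over a ball in $\C^2$. Choose a finite-dimensional space $\mathcal E$ spanned by all
Fourier modes up to some frequency, so large that the compression of $H(\theta)$ to $\mathcal E^\perp$ has
positive real part. Let $\mathsf M(\theta)$ be the Schur complement of $H(\theta)$ on $\mathcal E$, and put
$P=\det\mathsf M$. The matrix $\mathsf M(\theta)$ is holomorphic and its kernel has the same dimension as
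that of $H(\theta)$. For real $\theta$ it is Hermitian, with $n(\theta)$ negative eigenvalues.

Enlarging $\mathcal E$ multiplies $P$ by a nonvanishing function. The zeros of $P$ therefore define a
$\Gamma^*$-periodic divisor $F$ in $\C^2$, the \emph{Fermi curve}. Since $H(\theta)^*=H(\bar\theta)$, it is
invariant under
\[
\iota:\theta\mapsto\bar\theta,\qquad\text{that is,}\qquad(\alpha,\beta)\mapsto(-\bar\beta,-\bar\alpha).
\]
For $\beta\notin L$ we have $-\frac14H=(\db+\beta)(\alpha-\cA_\beta)$, where
\[
\cA_\beta f=-\partial f-(\db+\beta)^{-1}(Uf).
\]
So the zeros of $P(\cdot,\beta)$ are the eigenvalues of $\cA_\beta$, with their algebraic multiplicities
(\cite{GS}).

Fix $\delta>0$ smaller than a quarter of the distance between any two points of $L$. The next lemma shows in
particular that $P\not\equiv0$.

\begin{lemma}\label{ends}
There is a number $R_0$, depending on $u$, such that the following hold.
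\begin{enumerate}
\item Let $\dist(\beta,L)\geq\delta$. Every zero $\alpha$ of $P(\cdot,\beta)$ with $|w|\geq R_0$ lies in a
disc $|\alpha-\bar\mu|<\delta$, $\mu\in L$. Each of these discs with $|\beta+\mu|\geq R_0+\delta$ contains
exactly one zero, counted with multiplicity. The statement obtained by applying $\iota$ holds as well.
\item If $(\alpha,\beta)\in F$, $|\beta|<\delta$, $\dist(\alpha,\bar L)\geq\delta$ and $\alpha\to\infty$, then
$\alpha\beta\to-\pi e$.
\end{enumerate}
In particular $F$ contains no line $\beta=\mathrm{const}$.
\end{lemma}

\begin{proof}
We have $|\alpha-\bar\mu|+|\beta+\mu|\geq|w|$. If both terms are at least $\delta$, their product is at
least $\delta|w|/2$.

Suppose $\dist(\alpha,\bar L)\geq\delta$ and $\dist(\beta,L)\geq\delta$. Then
$(\partial+\alpha)^{-1}(\db+\beta)^{-1}$ has norm at most $2/(\delta|w|)$. For large $|w|$ the operator
$(\partial+\alpha)(\db+\beta)+tU$ is thus invertible for all $t\in[0,1]$. The number of eigenvalues in each
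disc is then independent of $t$, and it equals one for $t=0$. This proves (1).

In (2), let $f$ be a unit vector in the kernel. The same estimate on the modes $\mu\neq0$ gives
$\|f-\int f\|\to0$. Integrating the equation gives $\alpha\beta\int f=-\int Uf$, and (2) follows. The last
assertion follows from (1), (2) and periodicity, since $e>0$.
\end{proof}

\subsection{A first order operator}

Split the trivial bundle $\C^{n+1}$ over $M$ into $\C u$ and its orthogonal complement. Write $d=D+A$, where
the unitary connection $D$ preserves the splitting and
\[
A\xi=(u\cdot\xi)\,du-(du\cdot\xi)\,u
\]
exchanges the two summands. Denote the $\partial$ and $\db$ components by $D',A'$ and $D'',A''$. Then
$(D'')^*=-D'$ and $(A'')^*=-A'$.

Flatness of $d$ gives $[D',D'']+[A',A'']=0$ and $[D',A'']=[D'',A']$. Since $\partial\db u$ is parallel to $u$,
we also have $[D',A'']+[D'',A']=\partial A''+\db A'=0$. Therefore
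\begin{equation}\label{flat}
[D',D'']+[A',A'']=0,\qquad[D',A'']=[D'',A']=0 .
\end{equation}
These are the usual equations saying that $D+\lambda^{-1}A'dz+\lambda A''d\bar z$ is flat for all
$\lambda\neq0$ (\cite{Uh}, \cite{Hi}). This connection is unitary for $|\lambda|=1$.

\begin{definition}
We call $\beta\in\C$ \emph{generic} if $H$ is invertible at the corresponding real point and
$D''+\beta+\lambda A''$ is invertible for all $|\lambda|=1$.
\end{definition}

Points of $L$ are not generic, because $D''+A''=\db$.

\begin{lemma}
Almost every $\beta$ is generic.
\end{lemma}

\begin{proof}
The function $P$ is real-analytic and not identically zero on $\R^2$, so the first condition holds almost
everywhere.

The operator $D''+\beta+\lambda A''$ is elliptic of index zero. For $|\lambda|=1$ it is the $\db$ part of a
flat unitary connection, so its kernel consists of parallel sections. A nonzero kernel thus means that the
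character of $\Gamma$ determined by $\beta$ is a joint eigenvalue of the holonomy of
$D+\lambda^{-1}A'dz+\lambda A''d\bar z$. This holonomy is given by two commuting unitary matrices, smooth in
$\lambda$, and their joint spectrum is Lipschitz in $\lambda$. The exceptional $\beta$ modulo $L$ are
therefore covered by $O(1/\varepsilon)$ discs of radius $\varepsilon$, for every $\varepsilon>0$.
\end{proof}

Consider sequences $\Psi=(\Psi_j)_{j\geq0}$, where $\Psi_j$ is a section of $\C u$ for even $j$ and of
$(\C u)^\perp$ for odd $j$. We always write $\Psi_0=fu$. Define
\[
(\cD\Psi)_j=(D''+\beta)\Psi_j+A''\Psi_{j+1},\qquad
(\cD'\Psi)_j=(D'-\bar\beta)\Psi_j+A'\Psi_{j-1},
\]
with $\Psi_{-1}=0$. These operators map $\ell^2(H^1)$ to $\ell^2(L^2)$, and formally $\cD'=-\cD^*$. Elliptic
estimates hold uniformly in $j$, so elements of their kernels lie in $\ell^2(H^s)$ for every $s$.

By \eqref{flat}, the commutator $[\cD',\cD]\Psi$ vanishes at all levels $j\geq1$. At level $0$ the term
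$A'A''\Psi_0=-U\Psi_0$ is absent from $\cD'\cD\Psi$. Hence
\begin{equation}\label{comm}
[\cD',\cD]\Psi=(U\Psi_0,0,0,\dots).
\end{equation}
Pairing with $\Psi$ gives
\begin{equation}\label{bochner}
\|\cD'\Psi\|^2=\|\cD\Psi\|^2+\int_MU|f|^2 .
\end{equation}
Now $(\cD'\Psi)_0=((\partial-\bar\beta)f)u$, and $\|(\partial-\bar\beta)f\|=\|(\db+\beta)f\|$. So
\eqref{bochner} can be written as
\begin{equation}\label{Q}
Q_\beta(f)=\|\cD\Psi\|^2-\sum_{j\geq1}\|(\cD'\Psi)_j\|^2 .
\end{equation}

\subsection{Counting negative eigenvalues}

\begin{prop}\label{count}
Let $\beta$ be generic. Then $\dim\ker\cD=n(\beta)$, and $Q_\beta(f)<0$ for every nonzero
$\Psi\in\ker\cD$.
\end{prop}

\begin{proof}
Let $\tilde\cD$ be given by the same formula as $\cD$, on sequences indexed by $\Z$. The Fourier transform in
$j$ turns it into the family $D''+\beta+\lambda A''$, $|\lambda|=1$, so it is invertible. It differs from the
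direct sum of its compressions to $j\geq0$ and $j<0$ only by the term $A''\Psi_0$ at level $-1$. This term is
compact from $H^1$ to $L^2$, hence $\cD$ is Fredholm. We also note:
\begin{equation}\label{inj}
\text{if }\cD\Psi=0\text{ and }Uf=0,\text{ then }\Psi=0 .
\end{equation}
Indeed, $|A''\Psi_0|^2=U|f|^2=0$, so the extension of $\Psi$ by zero lies in $\ker\tilde\cD$.

Let $\cD\Psi=0$. By \eqref{Q}, $Q_\beta(f)\leq0$. If equality holds, $\cD'\Psi$ is concentrated at level $0$.
Then \eqref{comm} gives $(\db+\beta)(\partial-\bar\beta)f+Uf=0$. As $H$ is invertible, $f=0$, and $\Psi=0$ by
\eqref{inj}. This proves the second assertion and the inequality $\dim\ker\cD\leq n(\beta)$.

The range of $\cD'$ is $(\ker\cD)^\perp$. Thus, for $f$ in a subspace of codimension at most $\dim\ker\cD$,
we can solve
\[
\cD'\Psi=\big(((\partial-\bar\beta)f)u,0,0,\dots\big).
\]
Since $\partial-\bar\beta$ is injective, $\Psi_0=fu$. Then \eqref{Q} gives $Q_\beta(f)\geq0$. Hence
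$n(\beta)\leq\dim\ker\cD$.
\end{proof}

For $\beta\notin L$ and $\Psi\in\ker\cD$, put
\[
\hat\cA\Psi=-\cD'\Psi-\bar\beta\Psi-\big(((\db+\beta)^{-1}(Uf))u,0,0,\dots\big).
\]
By \eqref{comm}, $\hat\cA$ preserves $\ker\cD$. The terms containing $\bar\beta$ cancel, so the formula is
holomorphic in $\beta$. Explicitly,
\begin{equation}\label{Ahat}
(\hat\cA\Psi)_0=(\cA_\beta f)u,\qquad(\hat\cA\Psi)_j=-D'\Psi_j-A'\Psi_{j-1}\quad(j\geq1).
\end{equation}
For generic $\beta$, the map $\Psi\mapsto f$ therefore identifies $\ker\cD$ with an $\cA_\beta$-invariant
space $S(\beta)$ of dimension $n(\beta)$, on which $Q_\beta$ is negative. Negativity bounds
$\|(\partial-\bar\beta)f\|$ by a multiple of $\|f\|$. Consequently each eigenvalue $\alpha$ of $\cA_\beta$ on
$S(\beta)$ satisfies
\begin{equation}\label{wbound}
|w|\leq\sqrt{\max U}+\frac{\max U}{\dist(\beta,L)} .
\end{equation}

\section{The Fermi curve of a harmonic torus}

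\subsection{One half of the curve}

We show that the eigenvalues of $\cA_\beta$ on $S(\beta)$ vary holomorphically with $\beta$, and can appear or
disappear only at real points.

\begin{prop}\label{half}
There is a $\Gamma^*$-periodic effective divisor $X\leq F$ in $\C^2\setminus\R^2$ whose fibre over each generic
$\beta$ consists of the $n(\beta)$ eigenvalues of $\cA_\beta$ on $S(\beta)$. For large $|w|$, either $X$ is
empty, or it consists of the $\Gamma^*$-translates of one graph
\begin{equation}\label{end}
\beta=\varphi(\alpha)=-\frac{\pi e}\alpha+O(\alpha^{-2}),
\end{equation}
taken with multiplicity one.
\end{prop}

\begin{proof}
Let $\beta$ be generic. The shift $(\mathsf S\Psi)_j=\Psi_{j+2}$ acts on $\ker\cD$, and its eigenvalues have
modulus less than $1$. It commutes with $\hat\cA$. Indeed, by \eqref{Ahat} their commutator takes values in
elements of $\ker\cD$ concentrated at level $0$, and these vanish because $\db+\beta$ is injective.

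Consider a joint eigenvector, with $\hat\cA\Psi=\alpha\Psi$ and $\mathsf S\Psi=\lambda^2\Psi$, $\lambda\neq0$.
Then $\psi=\Psi_0+\lambda^{-1}\Psi_1$ is nonzero and satisfies
\[
(D''+\beta+\lambda A'')\psi=0,\qquad(D'+\alpha+\lambda^{-1}A')\psi=0 .
\]
Normalize $\|\psi\|=1$, pair both equations with $\psi$, and add the conjugate of the first to the second. We
get $w=(\lambda^{-1}-\bar\lambda)\overline{\langle A''\psi,\psi\rangle}$. Thus
\begin{equation}\label{nearreal}
|w|\leq\|A''\|_\infty\left(|\lambda|^{-1}-|\lambda|\right).
\end{equation}

Now fix $\beta_0\notin L$, not necessarily generic, and $\varepsilon>0$. The operator
$D''+\beta_0+\lambda A''$ is invertible for $\lambda=1$, hence for all $\lambda$ outside a discrete set.
Choose $\rho<1$ such that it is invertible on $|\lambda|=\rho$ and
$\|A''\|_\infty(\rho^{-1}-\rho)<\varepsilon$. Let $K(\beta)$ be the space of solutions of $\cD\Psi=0$ with
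$\sum\rho^{-2j}\|\Psi_j\|^2<\infty$.

Substituting $\rho^j\Psi_j$ for $\Psi_j$ replaces $A''$ by $\rho A''$. As in Proposition \ref{count},
$K(\beta)$ is then the kernel of a Fredholm operator, which is holomorphic in $\beta$ near $\beta_0$. Outside
a discrete set these kernels form a holomorphic vector bundle, and $\hat\cA$ is a holomorphic endomorphism of
it. By \eqref{wbound} and the density of generic points, the coefficients of
\[
p(\alpha,\beta)=\det\big(\alpha-\hat\cA|_{K(\beta)}\big)
\]
are bounded. They therefore extend holomorphically to a neighbourhood of $\beta_0$.

For generic $\beta$, the space $K(\beta)$ is the sum of the generalized eigenspaces of $\mathsf S$ in
$\ker\cD$ with eigenvalues of modulus less than $\rho^2$. By \eqref{nearreal}, the eigenvalues of $\hat\cA$ on
the other generalized eigenspaces have $|w|<\varepsilon$. So we may define $X$ on $\{|w|>\varepsilon\}$, for
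$\beta$ near $\beta_0$, as the divisor of $p$.

These local divisors contain no line $\beta=\mathrm{const}$ and have the prescribed generic fibres. Hence they
agree on overlaps, are periodic, and satisfy $X\leq F$. By Lemma \ref{ends} the set $F\cap\{\beta\in L\}$ is
discrete, so $X$ extends across it. Over a generic $\beta$ no eigenvalue has $w=0$, so all $n(\beta)$ of them
belong to $X$.

By \eqref{wbound}, $w$ is bounded on $X\cap\{\dist(\beta,L)\geq\delta/2\}$. For large $R$, the projection of
$X\cap\{|\beta|<\delta,\ |\alpha|>R\}$ to $\{|\alpha|>R\}$ is therefore proper. Its degree is at most one, by
Lemma \ref{ends}(1) and the inequality $X\leq F$. If the degree is one, we obtain the graph of a bounded
holomorphic function $\varphi$, and Lemma \ref{ends}(2) gives \eqref{end}.
\end{proof}

\subsection{The mean value of the rank}

Integrals over $X$ are taken modulo $\Gamma^*$ and with multiplicities. Since $X\leq F$, the area of $X$ is
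finite on each set $\{|w|\leq\mathrm{const}\}$. Let $X_R$ be obtained from $X$ by removing the part
$|\alpha|>R$ of the graph \eqref{end}. Let $\gamma_R$ be the circle $|\alpha|=R$ on this graph, oriented
positively in $\alpha$. If the graph is absent, $\gamma_R$ is empty.

\begin{lemma}\label{stokes}
Let $\eta$ be a $\Gamma^*$-periodic $1$-form on $\C^2$.
\begin{enumerate}
\item If $\eta$ is $C^1$ and $|\eta|=O(|w|)$ near $\R^2$, then $\int_{X_R}d\eta=\int_{\gamma_R}\eta$ for
large $R$.
\item If $\eta$ is smooth and vanishes for large $|w|$, then
$\int_Xd\eta=\int_{\C/L}n\,d(\eta|_{\R^2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply $\eta$ by a cutoff which vanishes for $|w|\leq\varepsilon$, equals $1$ for
$|w|\geq2\varepsilon$, and has gradient $O(1/\varepsilon)$. Apply Stokes' theorem. The error is bounded by a
constant times the area of $X\cap\{0<|w|\leq2\varepsilon\}$, which tends to zero.

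For (2), use $(\beta,w)$ as real coordinates, and let $\eta_0$ be the pullback of $\eta|_{\R^2}$ under
$(\beta,w)\mapsto(\beta,0)$. Counting points in the fibres gives
$\int_Xd\eta_0=\int_{\C/L}n\,d(\eta|_{\R^2})$. We can write
\[
\eta-\eta_0=d(aw+b\bar w)+\eta_1,
\]
where $a,b$ are smooth periodic functions vanishing for large $|w|$, and $\eta_1=O(|w|)$. By (1),
$\int_{X_R}d(\eta-\eta_0)=-\int_{\gamma_R}\eta_0$. This tends to zero, because the projection of $\gamma_R$ to
the $\beta$-plane has length $O(1/R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Lemma \ref{stokes}(1) to $\eta=w\,d\beta$. On $X$ we have $d\eta=d\bar\beta\wedge d\beta=2i\,dA$, where
$dA$ is the area element of the $\beta$-plane. Hence
\[
2i\int_{\C/L}n\,dA=\lim_{R\to\infty}\int_{\gamma_R}w\,d\beta .
\]
Since $Q_0(1)<0$, we have $n\geq1$ near $0$, so the left side is nonzero. The graph \eqref{end} is therefore
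present, and the right side equals $2\pi i\cdot\pi e$. Thus
\begin{equation}\label{area}
\int_{\C/L}n\,dA=\pi^2e .
\end{equation}
The area of $\C/L$ is $\pi^2$, which completes the proof.
\end{proof}

\begin{prop}\label{whole}
Away from $\R^2$ we have $F=X+\iota X$.
\end{prop}

\begin{proof}
The set $F\cap\R^2$ has zero area, so we may regard $Z=F-X-\iota X$ as a current on $\C^2/\Gamma^*$. The map
$\iota$ fixes $\R^2$ pointwise and reverses the orientation of complex curves. By Lemma \ref{stokes}(2), the
boundaries of $X$ and $\iota X$ cancel. So $Z$ is closed, and its multiplicity is constant on each irreducible
component of $F$. We must show that the union $|Z|$ of the components with nonzero multiplicity is empty.

Suppose that $\dist(\beta,L)\geq\delta$ and that $|w|$ is large. In this region $X$ has no points. The
translates of the image of \eqref{end} under $\iota$ give one point of $\iota X$ in each disc of Lemma
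\ref{ends}(1), and by that lemma they exhaust $F$. So $Z$ vanishes there. By symmetry, $Z$ also vanishes where
$\dist(\alpha,\bar L)\geq\delta$ and $|w|$ is large.

Hence, for large $|w|$, the curve $|Z|$ lies in the disjoint bidiscs $|\alpha-\bar\mu|<\delta$,
$|\beta-\mu'|<\delta$, with $\mu,\mu'\in L$, and does not approach their boundaries. A bidisc contains no
compact curve, so $w$ is bounded on $|Z|$. Then $|Z|/\Gamma^*$ is a compact curve in
$\C^2/\Gamma^*\cong(\C^*)^2$, and must be empty.
\end{proof}

\subsection{The area near the real plane}

From now on $C$ and $c$ denote positive absolute constants. Let $r$ be the covering radius of $\Gamma^*$, so
that $c\varkappa\leq r^2\leq C\varkappa$. Put
\[
m=r\sqrt e+r^2 .
\]
By \eqref{area}, the curve $X$ has about $e$ sheets over the $\beta$-plane. The next estimate says that, on
average, at most $Cm$ of them lie near the real plane.

\begin{prop}\label{mass}
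The area of $F\cap\{|w|\leq16r\}$ modulo $\Gamma^*$ is at most $Cm$. Consequently, the area of $F$ in a ball
of radius $16r$ centred at a real point is at most $Cr^2m$.
\end{prop}

\begin{proof}
Let $0<t\leq1/512$. Define a $C^2$ function $\Phi=\phi(|w|)$ by
\[
\phi'(\rho)=\frac\rho{1+s+ts^2},\qquad s=\frac\rho r .
\]
The eigenvalues of its Hessian in the $w$-plane are
\[
a=\frac{\phi'}\rho=\frac1{1+s+ts^2},\qquad b=\phi''=\frac{1-ts^2}{(1+s+ts^2)^2}.
\]
Note that $a+b=(2+s)/(1+s+ts^2)^2>0$. Since $w=\alpha+\bar\beta$, the Levi form of $\Phi$ on a vector
$(\alpha',\beta')$ is
\[
\mathcal L=\frac{a+b}4\left(|\alpha'|^2+|\beta'|^2\right)+2\operatorname{Re}\big(\Phi_{ww}\,\alpha'\overline{\beta'}\big),
\qquad|\Phi_{ww}|=\frac{|a-b|}4 .
\]
Minimizing over $\alpha'$ gives
\[
\mathcal L\geq\frac{ab}{a+b}|\beta'|^2=\frac{1-ts^2}{(1+s+ts^2)(2+s)}|\beta'|^2\geq-t|\beta'|^2 .
\]
For $s\leq16$ we have $ts^2\leq\frac12$, and so
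\[
\mathcal L\geq\tfrac12\min(a,b)\left(|\alpha'|^2+|\beta'|^2\right)\geq c\left(|\alpha'|^2+|\beta'|^2\right).
\]
Thus the form $\Omega=i\partial\db\Phi+t\,i\,d\beta\wedge d\bar\beta$ on $\C^2$ is nonnegative on $X$. Where
$|w|\leq16r$, it is at least $c$ times the area form of $X$.

Apply Lemma \ref{stokes}(1) to
\[
\eta=i\db\Phi=\frac{i\rho\phi'(\rho)}2\left(\frac{d\bar\alpha}{\bar w}+\frac{d\bar\beta}w\right).
\]
We have $\rho\phi'(\rho)\to r^2/t$ as $\rho\to\infty$, so \eqref{end} gives $\int_{\gamma_R}\eta\to\pi r^2/t$.
Together with \eqref{area}, this yields
\[
\int_X\Omega=\frac{\pi r^2}t+2\pi^2te .
\]
For $t=\min(1/512,\,r/\sqrt e)$, the right side is at most $Cm$. This bounds the area of
$X\cap\{|w|\leq16r\}$. The bound for $F$ follows from Proposition \ref{whole}, since $\iota$ is an isometry
preserving $|w|$.

Finally, a ball of radius $16r$ centred at a real point lies in $\{|w|\leq16r\}$ and contains at most $Cr^2$
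points of each $\Gamma^*$-orbit.
\end{proof}

\section{The rank of the extremal eigenvalue}

\subsection{Zeros on real lines}

We need a version of Crofton's inequality in which the lines pass through a fixed point and have real
directions. Let $B_a$ be the ball of radius $a$ about $0$ in $\C^2$.

\begin{lemma}\label{lines}
Let $G\not\equiv0$ be holomorphic in $B_8$, with zero divisor of area at most $\mu$. For a unit vector
$\omega\in\R^2$, let $Z(\omega)$ be the number of zeros of $\zeta\mapsto G(\zeta\omega)$ in $|\zeta|\leq1$,
counted with multiplicity. Then $\int_{\mathbb S^1}Z(\omega)\,d\omega\leq C\mu$.
\end{lemma}

\begin{proof}
We first normalize $\log|G|$. Its Riesz measure in $B_8$ has mass at most $C\mu$. Let $v\leq0$ be the Newtonian
potential of this measure, so that $\|v\|_{L^1(B_8)}\leq C\mu$. The function $h=\log|G|-v$ is harmonic.

The form $i\partial\db h$ has harmonic coefficients, and its pairing with a test form $\chi$ is bounded by
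$C\mu\|\chi\|_{C^2}$. It is therefore bounded by $C\mu$ in $C^2(B_7)$. By the $\partial\db$-lemma in a ball, it
equals $i\partial\db h_1$ on $B_6$ for a real function $h_1$ with $|h_1|\leq C\mu$. Put
$\psi=v+h_1-\sup h_1$. Then on $B_6$,
\[
\psi\leq0,\qquad\|\psi\|_{L^1}\leq C\mu,\qquad\psi-\log|G|\text{ is pluriharmonic}.
\]

Choose a point $(z_1,z_2)$ with $|z_k-i|<\frac12$ and $\psi(z_1,z_2)\geq-C\mu$. The harmonic measure at $z_k$ of
the upper half-disc of radius $3$ is at least $c$ times Lebesgue measure on $[-1,1]$. Using subharmonicity in
each variable in turn, we obtain
\[
\int_{[-1,1]^2}|\psi(x_1,x_2)|\,dx_1dx_2\leq C\mu .
\]

The Green function of the disc $|\zeta|<6$ is at least $c$ on pairs of points of the closed unit disc. Applying
the Riesz decomposition to $\psi(\zeta\omega)$ gives $Z(\omega)\leq C|\psi(\rho\omega)|$ for $0<\rho<1$.
Integration in polar coordinates finishes the proof.
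\end{proof}

We apply the lemma to $P$, after a translation and a dilation by $2r$. Let $p\in\R^2$, and let $\Pi$ be either
$\R^2$ or $\R\times i\R$; the second plane is a unitary image of the first. For $q\in p+\Pi$, let $Z(p,q)$ be the
number of zeros of $P$ on the closed segment $[p,q]$, counted with multiplicity along the segment. Lemma
\ref{lines} and Proposition \ref{mass} give
\begin{equation}\label{crofton}
\frac1{r^2}\int_{q\in p+\Pi,\ |q-p|\leq2r}Z(p,q)\,dq\leq Cm .
\end{equation}
The order of a zero of $P=\det\mathsf M$ along a line is at least the dimension of the kernel of $\mathsf M$ at
that point. Hence
\begin{equation}\label{kernels}
\sum_{\theta\in[p,q]}\dim\ker\mathsf M(\theta)\leq Z(p,q).
\end{equation}

\subsection{Tori}

\begin{proof}[Proof of Theorem \ref{thm1} for a torus]
For real $\theta$ the matrix $\mathsf M(\theta)$ is Hermitian. Its number of negative eigenvalues can change
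along a segment only where it has a kernel. By \eqref{kernels},
\[
\nu(u)\leq Z(0,q),\qquad|N(u)-n(q)|\leq Z(0,q)\qquad(q\in\R^2).
\]

Let $h$ be the convolution of the uniform probability densities on the Voronoi cell of $\Gamma^*$ and on the disc
of radius $r$. Then $h\leq1/(\pi r^2)$, the support of $h$ lies in $|q|\leq2r$, and the periodization of $h$ is
constant. By Theorem \ref{thm2}, $\int hn=e$. So \eqref{crofton} yields
\[
|N(u)-e|+\nu(u)\leq2\int h(q)Z(0,q)\,dq\leq Cm .
\]
Since $r^2\leq C\varkappa$, this is the required estimate.
\end{proof}

\subsection{Klein bottles}\label{klein}

A Klein bottle is conformal to the quotient of a rectangular torus $M=\C/(2\ell\Z+i\ell'\Z)$ of area $1$ by the
map $(x,y)\mapsto(x+\ell,-y)$. Lift the harmonic map to $M$, and keep the notation above for the lift. Let $\sigma$
be the involution induced on functions. Denote by $N_\pm$ and $\nu_\pm$ the index and the nullity of $H(0)$ on even
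and odd functions. The map on the Klein bottle has rank $N_+$, multiplicity $\nu_+$ and normalized energy $e/2$.

\begin{proof}[Proof of Theorem \ref{thm1} for a Klein bottle]
We already know that $|N_++N_--e|+\nu_++\nu_-\leq Cm$. It remains to show that $|N_+-N_-|\leq Cm$.

We have $\sigma H(\theta_1,\theta_2)\sigma=H(\theta_1,-\theta_2)$. On the plane $\Pi=\R\times i\R$ this operator is
$H(\theta)^*$. The space $\mathcal E$ is $\sigma$-invariant, so $\sigma\mathsf M(\theta)$ is a Hermitian matrix for
$\theta\in\Pi$. Let $\operatorname{sg}(\theta)$ be its signature, and let $d_\pm$ be the dimensions of the even and
odd parts of $\mathcal E$. Then
\[
\operatorname{sg}(0)=(d_+-2N_+-\nu_+)-(d_--2N_--\nu_-).
\]

Put $p=(\pi/\ell,0)\in\Gamma^*$, and note that $|p|\leq2r$. The operator $H(p)$ is conjugate to $H(0)$ by
multiplication by the odd function $e^{i\pi x/\ell}$. This exchanges the two parities, so
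\[
\operatorname{sg}(p)-\operatorname{sg}(0)=4(N_+-N_-)+2(\nu_+-\nu_-).
\]

Join $0$ to $p$ by two segments through a point $q\in\Pi$. By \eqref{kernels},
\[
|\operatorname{sg}(p)-\operatorname{sg}(0)|\leq2Z(0,q)+2Z(p,q).
\]
Average over the disc $|q-p/2|\leq r$ in $\Pi$ and use \eqref{crofton} at $0$ and at $p$. The left side is then at
most $Cm$, which proves the claim.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm3}]
We use two known facts.
\begin{enumerate}
\item If \eqref{bubble} is strict, there is a nonconstant harmonic map $u$ to a sphere such that
$\lambda_i(M,g_u)=2$ and $g_u$ attains $\Lambda_i(M,[g])$ (\cite{Pet}, \cite{KNPP2}).
\item Every smooth metric attaining $\Lambda_i(M,[g])$ is, up to scale, of this form (\cite{EI}).
\end{enumerate}
For such a map, $N(u)\leq i$. Iterating \eqref{bubble} gives $4\pi e(u)=\Lambda_i(M,[g])\geq8\pi i$. Therefore, by
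Theorem \ref{thm1},
\[
\tfrac12e(u)\leq e(u)-N(u)\leq C\left(\sqrt{\varkappa\,e(u)}+\varkappa\right).
\]
It follows that $2i\leq e(u)\leq C\varkappa$. For larger $i$ no such map exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{morse}]
Let $I$ be the immersion, $I^*$ a unit normal, and $\mathrm{II}$ the second fundamental form. The bipolar map
$u=I\wedge I^*$ into $\mathbb S^5$ is harmonic, with $|du|^2=2+|\mathrm{II}|^2$ (\cite{Law}). So $\Delta-|du|^2$ is
the Jacobi operator of $I$. The Gauss equation and the Gauss--Bonnet theorem give $\int|\mathrm{II}|^2=2a$. Thus
$e(u)=a/\pi$, and Theorem \ref{thm1} applies.
\end{proof}

\noindent{\bf Remark.} The Gauss map of a torus of constant mean curvature $\mathsf H$ and area $a$ in $\R^3$ is
harmonic, with $e=\mathsf H^2a/\pi$. Theorem \ref{thm1} therefore gives the asymptotics of the index of its Jacobi
operator as well. For earlier lower bounds see \cite{Ros}.

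\section{Examples and spectral curves}

\subsection{Sharpness}\label{sharp}

On any torus, compose a meromorphic function of degree two with the immersion $\mathbb S^2\to\mathbb S^{2l}$ given by
the spherical harmonics of degree $l$. The resulting harmonic map has $e=2l(l+1)$ and $\nu\geq2l+1$. So the order
$\sqrt e$ in Theorem \ref{thm1} cannot be lowered.

Next consider Lawson's bipolar torus $\tilde\tau_{a,b}$, where $a>b>0$ are coprime and $ab$ is even. Let $K$ and $E$
be the complete elliptic integrals. According to \cite{Lap},
\[
N=4a-2,\qquad e=4a\,E\!\left(\frac{\sqrt{a^2-b^2}}a\right),
\]
and the torus is rectangular, with sides $2\pi$ and $\frac4{a+b}K\!\left(\frac{a-b}{a+b}\right)$. Let $a\to\infty$
with $b/a\to t\in(0,1)$. Then $e/N\to E(\sqrt{1-t^2})>1$, while $\varkappa$ is comparable to $e$. Thus Weyl's law
fails for these surfaces, in exactly the regime where the error term of Theorem \ref{thm1} reaches the size of the
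main term.

\subsection{Relation to integrable systems}

Several ingredients of the proof are classical. The loop of flat connections is used as in Uhlenbeck \cite{Uh} and
Hitchin \cite{Hi}. The half-infinite sequences of section 2 are a form of Segal's Grassmannian model \cite{Seg}.
Complex Fermi curves of periodic Schr\"odinger operators, and their asymptotics as in Lemma \ref{ends}, were studied by
Krichever \cite{Kr} and by Kn\"orrer and Trubowitz \cite{KT}. The appearance of the energy as a residue, as in the proof
of Theorem \ref{thm2}, goes back to \cite{Hi}. Quadratic lower bounds for the energy in terms of the dimension of a space
of solutions are known for minimal spheres \cite{Bar} and for quaternionic holomorphic line bundles \cite{FLPP}. The
estimate for $\nu(u)$ is of the same kind.

The new steps are Propositions \ref{count} and \ref{half}, which show that one half of the Fermi curve counts the
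negative eigenvalues, and the area estimate of Proposition \ref{mass}. They do not use the classification of harmonic
tori of finite type \cite{BFPP}, and they apply to isotropic maps without change.

\smallskip
\noindent{\bf Remark.} The operator $\cD$ is Fredholm because $\db$ has index zero on flat bundles over a torus. This
fails in higher genus, and we do not know whether Theorem \ref{thm1} holds there.

\end{document}
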